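\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\tH}{\widetilde H}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}

\begin{document}
\title{The optimal H\"older exponent for sharp semiclassical\\ spectral asymptotics of Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
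\maketitle

\begin{abstract}
We study the counting function ($\gamma=0$) and the Riesz means of order $\gamma\in(0,1]$ of $-h^2\Delta+V$ in $L^2(\R^d)$, without a non-critical condition. For $d\ge3$, and for $d=2$ when $\gamma<1$, we show that the H\"older exponent of $V$ needed for the sharp remainder $O(h^{1+\gamma-d})$ is exactly
\[
\max\Big\{\frac34,\ \frac{1+\gamma}2,\ \frac{2(1+\gamma)}{d-1+\gamma}\Big\}.
\]
The estimate holds above this exponent, and there are counterexamples for every smaller one. In particular, the threshold for the counting function is $3/4$ in all dimensions $d\geq4$.
\end{abstract}

\section{Introduction}

Let $H_h=-h^2\Delta+V$ act in $L^2(\R^d)$. Put $g_0=\one_{(-\infty,0]}$ and $g_\gamma(t)=t_-^\gamma$ for $\gamma\in(0,1]$. The remainder in the Weyl law is
\[
\mathcal R_\gamma(h,V)=\Tr\big[g_\gamma(H_h)\big]-\frac1{(2\pi h)^d}\int_{\R^{2d}}g_\gamma(p^2+V(x))\,dx\,dp .
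\]
For $d\geq3$, Frank \cite{F} proved that it is $o(h^{-d})$ whenever $V\in L^1_{loc}$ and $V_-\in L^{\gamma+d/2}$. For smooth potentials, Helffer and Robert \cite{HR1,HR2} obtained
\begin{equation}\label{sharp}
|\mathcal R_\gamma(h,V)|\le Ch^{1+\gamma-d},
\end{equation}
and the harmonic oscillator shows that this order cannot be improved.

Mikkelsen \cite{M} proved \eqref{sharp} under finite smoothness near the classically allowed region. His theorem requires $d\ge3$ and $V\in C^{1,1/2}$ if $\gamma=0$. If $\gamma>0$ it requires $d\ge4$ and $V\in C^{2,\mu}$ with $\mu\ge\max(\frac32\gamma-\frac12,0)$. He conjectured that Lipschitz continuity suffices for the counting function, and asked whether Frank's assumptions might suffice. In this paper we determine the H\"older exponent at which \eqref{sharp} ceases to hold.

\subsection{Sharp asymptotics}

\begin{definition}
Write $s\in(0,2]$ as $s=k+\mu$ with $k\in\{0,1\}$ and $\mu\in(0,1]$. We let $\mathcal C^s$ be the space of bounded functions in $C^{k,\mu}(\R^d)$, with its usual norm $\|\cdot\|_{\mathcal C^s}$. Thus $\mathcal C^1$ consists of the bounded Lipschitz functions.
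\end{definition}

\begin{assumption}\label{ass}
The function $V\in L^1_{loc}(\R^d)$ is real. There are $\nu>0$, a compact set $\mathcal K$ and $\widetilde V\in\mathcal C^s$ such that $V\ge\nu$ outside $\mathcal K$ and $V=\widetilde V$ within distance $\nu$ of $\mathcal K$.
\end{assumption}

The operator $H_h$ is then defined by its quadratic form.

\begin{thm}\label{main}
Let $d\ge2$ and $\gamma\in[0,1]$, with $\gamma<1$ if $d=2$. Put
\[
s_1=\max\Big\{\frac34,\frac{1+\gamma}2\Big\},\qquad s_2=\frac{2(1+\gamma)}{d-1+\gamma}.
\]
\begin{enumerate}
\item[(i)] If $V$ satisfies Assumption~\ref{ass} with $s>s_1$ and $s\ge s_2$, then \eqref{sharp} holds for all $h\in(0,1]$. The constant depends only on $d,\gamma,s,\nu,\mathcal K$ and a bound for $\|\widetilde V\|_{\mathcal C^s}$.
\item[(ii)] If $0<s<\max(s_1,s_2)$, there is $V\in\mathcal C^s$ satisfying Assumption~\ref{ass} such that
\[
\limsup_{h\to0}h^{d-1-\gamma}|\mathcal R_\gamma(h,V)|=\infty .
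\]
\end{enumerate}
\end{thm}

For example, the condition in (i) reads as follows.
\[
\begin{array}{c|ccc}
 & d=2 & d=3 & d\ge4\\ \hline
\gamma=0 & s=2 & s\ge1 & s>3/4\\
\gamma=1 & - & s\ge4/3 & s>1
\end{array}
\]
The corresponding exponents in \cite{M} are $3/2$ for $\gamma=0$, $d\geq3$, and $3$ for $\gamma=1$, $d\ge4$. Part (i) contains the Lipschitz conjecture, and part (ii) answers the question about Frank's assumptions in the negative. The only exponent which the theorem does not decide is the endpoint $s=s_1$, when $s_1\ge s_2$.

Sharp asymptotics for non-smooth coefficients go back to Zielinski and Ivrii. Bronstein and Ivrii \cite{BI} treated the counting function when the first derivatives have a logarithmic modulus of continuity, and Ivrii \cite{I} included boundaries and degenerate energies. For operators on $\R^d$ see also \cite{Z,M2,M3}. These works place the operator between two regularised operators and analyse their propagators. All of them assume more than one derivative.

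\subsection{Non-sharp asymptotics}

Below the threshold we still obtain the optimal power of $h$ in a range of exponents.

\begin{thm}\label{main2}
Let $d$ and $\gamma$ be as in Theorem~\ref{main}, let $s\in(0,2]$, and put
\[
\kappa=\min\Big\{1+\gamma,\ 2s,\ \frac{s(d+2\gamma)}{2+s}\Big\}.
\]
\begin{enumerate}
\item[(i)] Suppose that $s\ge1$, or that $s>3/4$ and $d\ge4$. Under Assumption~\ref{ass} we have $|\mathcal R_\gamma(h,V)|\le Ch^{\kappa-d}$, with an extra factor $\log(2/h)$ if $\kappa=2s=1+\gamma$. The constant is uniform as in Theorem~\ref{main}.
\item[(ii)] If $\kappa<\kappa'\le1+\gamma$, there is $V\in\mathcal C^s$ satisfying Assumption~\ref{ass} for which $h^{d-\kappa'}\mathcal R_\gamma(h,V)$ is unbounded as $h\to0$.
\end{enumerate}
\end{thm}

\subsection{Organisation of the paper}

Section~\ref{sec2} fixes notation and introduces a one-way operator, for which one coordinate plays the role of time. In Section~\ref{sec3} we show that momentum is almost conserved when $s>3/4$. The mechanism is that of velocity averaging \cite{GLPS}; see \cite{GM} for its quantum version. We then solve a periodic model problem by means of a sum rule of the kind used by Harrell and Stubbe \cite{HS}, which we integrate in $h$ as Stubbe does in \cite{St}. Section~\ref{sec4} proves the upper bounds by Ivrii's multiscale method, organised as in \cite{So,M}. For $s\ge1$ only Sections~\ref{model} and~\ref{sec4} are needed.

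Section~\ref{sec5} contains the counterexamples. The one for $s<3/4$ guides Gaussian beams (compare \cite{R}) along many intersecting spheres, in analogy with the channelling of particles in bent crystals \cite{T}.

\section{Preliminaries}\label{sec2}

We write $P=-ih\nabla$, $\jb{x}=(1+|x|^2)^{1/2}$, and $\Op$ for the semiclassical Weyl quantisation. The operator norm is $\|\cdot\|$ and the Schatten norms are $\|\cdot\|_p$. In an operator identity, $O(a)$ is an operator of norm at most $Ca$. For the Weyl calculus and the Helffer--Sj\"ostrand formula we refer to \cite{Zw}.

\subsection{The one-way operator}

From here to the end of Section~\ref{seccomm} we assume that $d\ge4$, $3/4<s<1$ and
\[
H=P^2-1+W,\qquad \operatorname{supp}W\subset B(0,4),\qquad \|W\|_{\mathcal C^s}\le c_0 .
\]
Let $W_h$ be the convolution of $W$ with an even mollifier at scale $h$. Then $W-W_h=h\dv r$, where $r$ has compact support, and $r$, $W-W_h$ and $(h\partial)^\alpha W_h$ for $\alpha\ne0$ are all $O(h^s)$. We often use that $h^{2s}\le h$.

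Write $x=(t,y)\in\R\times\R^{d-1}$ and $p=(p_1,p')$. Let $\psi$ be a smooth cutoff which equals $1$ on the unit ball and vanishes outside the ball of radius $2$. For a small constant $c$ set
\begin{gather*}
m(w,p')=\psi(4w)\psi(p'/c)\big(1-\tfrac12p'^2-\sqrt{1-w-p'^2}\big),\\
\mathcal H(t)=\tfrac12P'^2-1+\Op\big(m(W_h(t,y),p')\big),\qquad \tH=P_1+\mathcal H(t).
\end{gather*}
Let $U(t,t_0)$ be the unitary propagator of $ih\partial_t-\mathcal H(t)$ in $L^2(\R^{d-1})$. Then
\begin{equation}\label{conj}
\tH=U(t,0)P_1U(t,0)^* .
\end{equation}

Let $S^0$ consist of the symbols $a(W_h(x),p)$, where $a$ is smooth and its derivatives are bounded by a fixed power of $\jb p$. Let $S^1$ consist of the symbols $h\nabla W_h\cdot a$ with $a\in (S^0)^d$. Let $S^2$ consist of the symbols $h\dv_xr+r_0$, where $h^{-s}r$, $h^{-1}r_0$ and all their derivatives $(h\partial_x)^\alpha\partial_p^\beta$ decay rapidly in $(x,p)$, uniformly in $h$. If one factor has compact support in $p$, then modulo $S^2$ the Weyl product satisfies
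\begin{equation}\label{calc}
a\#b\equiv ab+\tfrac h{2i}\{a,b\}\quad(a,b\in S^0),\qquad a\#b\equiv b\#a\equiv ab\quad(a\in S^1,\ b\in S^0).
\end{equation}
Indeed, use the Taylor expansion of the Weyl product in the variables $(x/h,p)$, with integral remainder. Each remainder term contains two derivatives $h\partial_x$. If they act on different factors, the term is $O(h^{2s})$. Otherwise Leibniz' rule moves one of them outside the product, up to such a term. In the same way, $S^2$ is stable under Weyl multiplication by $S^0$.

Let $\mathfrak R$ be the class of operators
\[
\int w_\xi(x)e^{i\xi\cdot P}d\xi+O(h),\qquad w_\xi=h\dv r_\xi,\qquad \|w_\xi\|_{L^2\cap L^\infty}+\|r_\xi\|_{L^2\cap L^\infty}\le C_Nh^s\jb\xi^{-N}.
\]
Fourier expansion in $p$ shows that $\Op(S^2)\subset\mathfrak R$. Together with Leibniz' rule, it also shows that $\Op(a)(W-W_h)\in\mathfrak R$ and $\Op(a)\mathfrak R\subset\mathfrak R$ when $a\in S^0$ has compact support in $p$.

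Put $\mu=(1-W_h-p'^2)^{1/2}$, $b=(p_1+\mu)^{1/2}$, $\vartheta(p)=\psi(4(p-e_1))$ and $J=\Op(\vartheta b)$.

\begin{lemma}\label{inter}
Let $\chi,\chi_+\in C_0^\infty(\{|p'|<c\})$ with $\chi_+=1$ near $\operatorname{supp}\chi$, and regard them as functions of $P'$. Then
\[
\tH\chi J=[\tH,\chi]\chi_+J+O(1)H+\chi\sR,\qquad \sR\in\mathfrak R .
\]
The constants are polynomial in finitely many derivatives of the cutoffs and in the inverse distance between the supports of $\chi$ and $1-\chi_+$.
\end{lemma}

\begin{proof}
Choose $\chi'$ with $\chi\chi'=\chi$ and $\chi_+=1$ near its support. For $|p'|<c$ the symbol of $\tH$ is $\tilde a=p_1-\mu$, and $a:=p^2-1+W_h=b^2\tilde a$. Hence the leading terms of $\tilde a\#(\vartheta b)$ and $(\vartheta/b)\#a$ agree there. Since $\{1/b,b^2\tilde a\}=\{\tilde a,b\}$, the next terms agree where $\vartheta$ is locally constant. Elsewhere $a$ is bounded away from zero, so their difference lies in $S^1a$. By \eqref{calc}, $\chi'\tH J\in O(1)H+\mathfrak R$. Finally,
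\[
[\tH,\chi](1-\chi_+)J=-\chi\,\chi'\Op(m)(1-\chi_+)J\in\chi\Op(S^2),
\]
because the supports of $\chi'$ and $1-\chi_+$ are disjoint.
\end{proof}

\subsection{Phase space translations}

Here and in Section~\ref{secone} operators act in $L^2(\R^{d-1})$, with position $Y$ and momentum $P$. We put $\tr=h^{d-1}\Tr$ and write $|A|_p$ for the corresponding Schatten norms.

For $a=(z,q)$ let $\mathsf W_a$ be the Weyl unitary for which $\sT_aA=\mathsf W_a^*A\mathsf W_a$ satisfies $\sT_aY=Y+z$ and $\sT_aP=P+q$. It multiplies $e^{i(k\cdot Y+\zeta\cdot P)}$ by $e^{i(k\cdot z+\zeta\cdot q)}$. We call $(k,\zeta)$ the frequency, and let functions of $(k,\zeta)$ act on operators as Fourier multipliers on the Weyl symbol. Bounded multipliers are bounded for $|\cdot|_2$. Fourier transforms of finite measures are superpositions of the $\sT_a$, so they are also bounded for the operator norm.

\begin{lemma}\label{lip}
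Let $G$ be bounded, with frequencies in $\{|k|\le C/\ell,\ |\zeta|\le CR\}$, where $\ell=\infty$ is allowed. Let $\Omega$, $[\Omega,Y]$ and $[\Omega,P]$ be bounded. Then $[\Omega,G]$ is a weak integral, against a measure of total variation at most $C'$, of products of two factors. One factor is a translate of $G$. The other is a translate of $\ell^{-1}[\Omega,Y_j]$ or of $R[\Omega,P_j]$. The constant $C'$ is independent of $h,\ell,R$.
\end{lemma}

\begin{proof}
Average $\sT_a\Omega$ against a band-limited Schwartz function of integral one, on the scales $|z|\sim hR$ and $|q|\sim h/\ell$, and call the result $\overline\Omega$. By the fundamental theorem of calculus, $\Omega-\overline\Omega$ is a superposition of translates of $R[\Omega,P_j]$ and $\ell^{-1}[\Omega,Y_j]$. It remains to treat $\overline\Omega$, whose frequencies satisfy $hR|k'|\le1$ and $h|\zeta'|/\ell\le1$.

For exponentials $E,E'$ with frequencies $(k,\zeta)$, $(k',\zeta')$ we have
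\[
[E',E]=\big(1-e^{ih(\zeta\cdot k'-k\cdot\zeta')}\big)E'E .
\]
On the frequencies in question the scalar factor equals $hRk'\cdot m_1+h\ell^{-1}\zeta'\cdot m_2$, where $m_1,m_2$ are fixed $C_0^\infty$ functions of $(\ell k,\zeta/R,hRk',h\zeta'/\ell)$. Moreover $hk'E'=[P,E']$ and $h\zeta'E'=[E',Y]$. Fourier expansion of $m_1,m_2$ gives the representation for exponentials. It extends to $G$ and $\overline\Omega$ by separate weak-$*$ continuity.
\end{proof}

Let $\beta\in C_0^\infty(\R\times\R^{d-1})$ and $G=\Op(\beta(W_h(t,y),p))$. We decompose $\beta(0,P)$ into pieces $G_{\infty R}$ with $|\zeta|\sim R$. We decompose $G-\beta(0,P)$ into pieces $G_{\ell R}$ with $|k|\sim1/\ell$ and $|\zeta|\sim R$. Here $\ell\le1\le R$ are dyadic, and the value $1$ includes all lower frequencies. Then
\begin{equation}\label{pieces}
\|G_{\infty R}\|\le CR^{-3},\qquad \|G_{\ell R}\|+|G_{\ell R}|_2\le Cc_0\ell^sR^{-3}\quad(\ell\le1).
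\end{equation}
Let $v=\Op(\partial_pm)$. Since $m(0,p)=O(|p|^4)$, for any $K\geq1$ we can choose first $c$ and then $c_0$ so small that
\begin{equation}\label{small}
\sum_{\ell\le\infty}\sum_RR\|v_{\ell R}\|\le K^{-1},\qquad\sum_R\|v_{\ell R}\|\le\ell^s\quad(\ell\le1).
\end{equation}

\section{Auxiliary results and model problem}\label{sec3}

\subsection{Almost conservation of momentum}\label{secone}

\begin{prop}\label{holder}
If $c$ and $c_0$ are small enough, then for every $\beta$ as above the operators $X(t)=U(t,0)^*\Op(\beta(W_h(t,y),p))U(t,0)$ satisfy
\[
|X(t)-X(t')|_2\le C|t-t'|^s\qquad\text{for }|t-t'|\le1,\ h\leq1 .
\]
\end{prop}

\begin{proof}
Fix $0<\epsilon<s-3/4$ and $T\in(0,1]$, and put $\sigma=T^{2s}$. We assume \eqref{small} and choose $K$ in Step~4. Until then, constants which depend on $K$ are written $C_K$. Call an operator $f$ \emph{controlled} if $\|f\|\le C$ and $|f|_2^2\le C\sigma$. Put $[D]=\max(|D|_1,\sigma\|D\|)$, so that a product of two controlled operators has $[D]\le C\sigma$.

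For $\tau=|t-t_0|\le T$ write $U=U(t,t_0)$, $\alpha_tA=U^*AU$ and $Z(t)=\alpha_tP-P$. The Heisenberg equations are
\begin{equation}\label{heis}
\dot Z=\alpha_tF,\qquad \partial_t\alpha_tY=P+Z+\alpha_tv,
\end{equation}
where $F=-\Op(\nabla_ym)$ satisfies $|F_{\ell R}|_2\le C_K\ell^{s-1}R^{-3}$ and $F_{\infty R}=0$. For $a=(z,q)$ put
\[
\ell_a=|z|+\tau|q|,\qquad\varrho=\tau/T+(\ell_a/T)^{1/2}.
\]
Let $B\geq1$ be the least constant such that
\begin{equation}\label{B}
|\tr D(\sT_a-1)Z(t)|\le B\varrho\,[D]
\end{equation}
for all such $t_0,t,a$ and all trace class $D$. It is finite for fixed $h$. We will bound it independently of $h$ and $T$.

\emph{Step 1: positions.} Put $\Delta(t)=(\sT_a-1)\alpha_tY-z-(t-t_0)q$. We claim that for $\varrho\le1$
\begin{equation}\label{pos}
|\tr D\Delta(t)|\le C\tau\big(K^{-1}|q|\,|D|_1+B\varrho[D]\big).
\end{equation}
By \eqref{heis}, $\dot\Delta=(\sT_a-1)Z+(\sT_a-1)\alpha_tv$. Fix the final time and put $L=T\varrho^2$. Then $\ell_a\le L$, $L^s\le\varrho$ and $\tau L^{s-1}\le1$. The pieces of $v$ with $\ell<L$ have total norm at most $C\varrho$. To the other pieces apply Lemma~\ref{lip} with $\Omega=U\mathsf W_aU^*$. By \eqref{small} their contribution is a superposition of bounded multiples of unitary conjugates of
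\[
(\sT_a-1)\alpha_tP=q+(\sT_a-1)Z\qquad\text{and}\qquad(\sT_a-1)\alpha_tY=\Delta+O(L),
\]
with total weights $C/K$ and $CL^{s-1}$ respectively. Gronwall's inequality, in the norm dual to the bracket in \eqref{pos}, proves the claim.

\emph{Step 2: translations almost commute with the evolution.} Let $R\ge1$, let $S_R$ be the multiplier $\one_{\{|k|\le4/\ell,\,|\zeta|\le R\}}$, and put $a'=(z+(t-t_0)q,q)$. For controlled $f$ we claim that
\begin{equation}\label{transp}
\big|S_R(\alpha_t^{-1}\sT_a-\sT_{a'}\alpha_t^{-1})f\big|_2\le C\frac{\tau|q|}{K\ell}|f|_2+C\big(B(R+\tau/\ell)\varrho\sigma\big)^{1/2}.
\end{equation}
This is trivial if $\varrho\ge1$. Otherwise let $\Omega=\mathsf W_{a'}^*U\mathsf W_aU^*$. Then
\[
\sT_a\alpha_tG-\alpha_t\sT_{a'}G=\alpha_t\big(\Omega^*[\sT_{a'}G,\Omega]\big),
\]
and this equals $(\sT_a-1)Z$ for $G=P$ and $\Delta$ for $G=Y$. Let $G$ be controlled, with frequencies in twice the box of $S_R$. Lemma~\ref{lip}, \eqref{B} and \eqref{pos} give
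\[
|\tr f(\sT_a\alpha_tG-\alpha_t\sT_{a'}G)|\le C\frac{\tau|q|}{K\ell}|f|_2|G|_2+CB(R+\tau/\ell)\varrho\sigma .
\]
Replace $a$ by $-a$ and take $G^*=\Psi^2(\alpha_t^{-1}\sT_a-\sT_{a'}\alpha_t^{-1})f$, where $\Psi$ is a smooth real cutoff equal to $1$ on the box. This yields \eqref{transp}.

\emph{Step 3: transport of frequencies.} Let $\ell<T$, let $f$ be controlled, and let $I$ be the interval between $t_0$ and a final time, of length $\tau\le T$. Put $g(t)=\Psi_\ell\alpha_t^{-1}f$ for $t\in I$. Here $\Psi_\ell$ is a smooth function of $\ell k$, equal to $1$ for $\frac12\le\ell|k|\le2$ and supported in $\frac14\le\ell|k|\le4$. We claim that for $t,t'\in I$ with $|t-t'|\le KR\ell$,
\begin{equation}\label{onestep}
|S_Rg(t)|_2^2\le C\Big|\Big\langle\frac{\zeta-(t-t')k}R\Big\rangle^{-3/4}g(t')\Big|_2^2+C_KBR^{1-\epsilon}(\ell/T)^{1/2-2\epsilon}\sigma .
\end{equation}
We may assume $R\le(T/\ell)^{1/2}$, since otherwise the last term dominates. We use \eqref{transp} with initial time $t'$, and denote the evolution from $t'$ to $t$ by $\alpha^{-1}$. For translations on the scales $|z|\sim K\ell$ and $|q|\sim1/R$, the last term of \eqref{transp} is at most
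\[
\mathsf e=C_K\big(BR(\ell/T)^{1/2}\sigma\big)^{1/2},
\]
and it grows polynomially beyond these scales. Since $\Psi_\ell$ is a superposition of translations with $q=0$, we get $|S_R(g(t)-\alpha^{-1}g(t'))|_2\le \mathsf e$.

Split $g(t')=\sum_{i=0}^{i_1}g_i$ smoothly according to $|\zeta-(t-t')k|\sim2^iR$. Here $2^{i_1}\sim T/\ell$, and the first and last pieces include all lower and all higher values. For $i\ge1$ write
\[
g_i=\int\big(1-\sT_{(-(t-t')q,\,q)}\big)g_i'\,d\gamma_i(q),
\]
where $\gamma_i$ is a Gaussian probability measure of width $(2^iR)^{-1}$. The operator $g_i'$ is obtained by dividing the multiplier of $g_i$ by $1-\hat\gamma_i(\zeta-(t-t')k)$. So it is controlled, and $|g_i'|_2\le C|g_i|_2$. For these translations $a'=(0,q)$, and $S_R(1-\sT_{(0,q)})$ has norm at most $R|q|$. Hence \eqref{transp} gives
\[
|S_R\alpha^{-1}g_i|_2\le C2^{-i}|g_i|_2+\mathsf e .
\]
For $i=i_1$ the first term is at most $\mathsf e$. Summing and using the Cauchy--Schwarz inequality, we obtain \eqref{onestep}.

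\emph{Step 4: averaging.} Let $M_\ell(R)$ be the mean of $|S_Rg(t)|_2^2$ over $I$. We consider a general controlled $f$, for which we put $\ell_a=\infty$, and also $f=(\sT_a-1)f'$ with $f'$ controlled. In both cases we claim that
\begin{equation}\label{avg}
M_\ell(R)\le C_KR^{1-\epsilon}\sigma\Big[\big(\min(\ell,\ell_a)/\tau\big)^{1-\epsilon}+B(\ell/T)^{1/2-2\epsilon}\Big].
\end{equation}
Suppose first that $KR\ell\ge\tau$. If $\ell\le\ell_a$, the bound follows from $M_\ell\le C\sigma$. If $\ell_a<\ell$, it follows from \eqref{onestep} with $t'=t_0$, because
\[
|e^{i(k\cdot z+\zeta\cdot q)}-1|\le C_K\min\big\{1,\ (R\ell_a/\tau)\jb{(\zeta-(t-t_0)k)/R}\big\}.
\]
Suppose next that $KR\ell<\tau$. Divide $I$ into intervals of length between $KR\ell/2$ and $KR\ell$, and average \eqref{onestep} over $t,t'$ in the same interval. Since $|k|\sim1/\ell$, the mean in $t$ of the squared weight is at most $CK^{-1}\jb{\zeta/KR}^{-3/2}$. Thus
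\[
M_\ell(R)\le\frac CK\sum_{i\ge0}2^{-3i/2}M_\ell(2^iKR)+C_KBR^{1-\epsilon}(\ell/T)^{1/2-2\epsilon}\sigma .
\]
The first term is at most $CK^{-\epsilon}R^{1-\epsilon}\sup_{R'\geq1}R'^{\epsilon-1}M_\ell(R')$, and this supremum is finite. Fix $K$ with $CK^{-\epsilon}\le\frac12$. Absorbing the supremum proves \eqref{avg}.

\emph{Step 5: the bound for $B$.} We have $|\tr fZ|\le\int_I|\tr F\alpha_t^{-1}f|\,dt$. Use \eqref{avg} for the pieces $F_{\ell R}$ with $\ell<T$, and $|f|_2^2\le C\sigma$ for the others. The series $\sum_{\ell<T}(\ell/T)^{s-3/4-\epsilon}$ converges, so
\begin{equation}\label{Zbound}
|\tr fZ|\le C\sigma\Big[(\tau/T)^{\frac{1+\epsilon}2}\min(1,\ell_a/T)^{s-\frac{1+\epsilon}2}+B^{1/2}\tau/T\Big].
\end{equation}
The first term in brackets is at most $\min(1,\varrho)^{2s-(1+\epsilon)/2}\le\varrho$. Take $f=(\sT_{-a}-1)\sigma D$ with $[D]\le1$. We obtain $B\le CB^{1/2}$, that is, $B\le C$. Now \eqref{Zbound} shows that
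\begin{equation}\label{Zfinal}
|\tr fZ|\le C\sigma\qquad\text{for every controlled }f .
\end{equation}

\emph{Step 6: conclusion.} Let $G=\Op(\beta(W_h(t_0,y),p))$, and let $U_0$ be the propagator of $P^2/2$ from $t_0$ to $t$. Each of the following changes $G$ by $O(T^s)$ in $|\cdot|_2$: replacing $t_0$ by $t$, conjugating by $U_0$, and discarding the pieces with $\ell<T$. Apply Lemma~\ref{lip} with $\Omega=UU_0^*$ to the remaining pieces. Up to unitary factors, $[\Omega,P]$ is $Z$ and $[\Omega,Y]$ is $\int Z+O(T)$. By \eqref{pieces} and \eqref{Zfinal}, every controlled $f$ of finite rank satisfies
\[
|\tr f(X(t)-X(t_0))|\le C\sigma+C\sum_{T\le\ell\le1}T\ell^{s-1}\sigma^{1/2}\le C\sigma .
\]
Let $A$ be a finite rank compression of the bounded operator $X(t)-X(t_0)$. If $|A|_2^2\ge\sigma$, then $f=\sigma^{1/2}A^*/|A|_2$ is controlled. Hence $|A|_2\le CT^s$ in all cases, which proves the proposition.
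\end{proof}

\subsection{The remainder terms}

We return to $L^2(\R^d)$. Let $h\le\eta\le1$ and put
\[
T=h/\eta,\qquad \sN=h^{1-d}T^{2s-1}.
\]
An operator $\Pi$ with values in $L^2(\R^d)$ has \emph{level} $\eta$ if $\|\Pi\|\le C$ and $\|H\Pi\|\le C\eta$.

\begin{lemma}\label{bil}
Let $\eta$ be small, $\Pi$ of level $\eta$, $\sR\in\mathfrak R$ and $\chi\in C_0^\infty(\{|p'|<c\})$. Then $\sR\Pi=\sR'+O(\eta T^s)$, where for $0<\eta'\le C\eta^{1/2}$
\[
\big\|\one_{[-\eta',\eta']}(\tH)\chi(P')\sR'\big\|_2^2\le C\eta'\eta^{1/2}h^{2s-d}.
\]
\end{lemma}

\begin{proof}
Put $\theta=\eta^{1/4}$ and $\tau=h/\theta^2\le\theta^2$. We first decompose an arbitrary operator $\Pi_0$ of level $\theta^2$. Take smooth partitions of unity $\sum\varphi_Q^2=1$, on cubes $Q$ of size $\tau$, and $\sum\psi_\nu(P)^2=1$, where $\psi_\nu$ are the translates of one bump of size $\theta$ to the points $p_\nu\in\theta\Z^d$. Let $W_Q$ be $W$ truncated to its range of values on $\operatorname{supp}\varphi_Q$. Its oscillation is at most $C\tau^s\le C\theta$. Parseval's identity in $\nu$ gives
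\[
\sum_\nu\|[W_Q,\psi_\nu]u\|^2\le C(h/\theta)^{2s}\|u\|^2\le C\theta^4\|u\|^2 .
\]
Hence $u_{Q\nu}=\psi_\nu\varphi_Q\Pi_0u$ satisfies $\sum\|(P^2-1+W_Q)u_{Q\nu}\|^2\le C\theta^4\|u\|^2$.

Write $\nu\sim Q$ if $|p_\nu^2-1+W|\le C_1\theta$ at the centre of $Q$. If $C_1$ is large, ellipticity shows that the other terms have $\sum\|u_{Q\nu}\|^2\le C\theta^2\|u\|^2$. For $\nu\sim Q$ we replace $P^2-1+W_Q$ by $L_{Q\nu}=2p_\nu\cdot P-p_\nu^2-1+W_Q$, with error $O(\theta^2)$. With $G_{Q\nu}=\theta^2\psi_\nu(L_{Q\nu}+i\theta^2)^{-1}$ this gives
\begin{equation}\label{dec}
\Pi_0=\sum_Q\sum_{\nu\sim Q}\varphi_QG_{Q\nu}B_{Q\nu}+O(\theta),\qquad\sum B_{Q\nu}^*B_{Q\nu}\le C .
\end{equation}
The group generated by $L_{Q\nu}$ consists of translations times unimodular functions. So the kernel of $G_{Q\nu}G_{Q\nu}^*$ is bounded by
\[
C_N(\theta/h)^d\int_\R e^{-|t|}\jb{\theta(x-x'-2t\tau p_\nu)/h}^{-N}dt .
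\]
Consequently, for $w\in L^2$,
\begin{equation}\label{tubes}
\sum_{\nu\sim Q}\|wG_{Q\nu}\|_2^2\le C\theta^2h^{-d}\|w\|_{L^2}^2,\qquad
\|G_{Q'\mu}^*wG_{Q\nu}\|_2^2\le\frac{C\theta^{d+2}h^{-d}}{\theta+|p_\mu\wedge p_\nu|}\|w\|_{L^2}^2 .
\end{equation}
In the second bound, $w$ may be restricted to momenta $k$ with $|p_\mu-p_\nu-k|\le C\theta$. For neighbouring $Q,Q'$ and fixed $k$, the sum over such $\mu\sim Q'$ and $\nu\sim Q$ satisfies
\begin{equation}\label{count}
\sum(\theta+|p_\mu\wedge p_\nu|)^{-1}\le C\theta^{2-d}(\theta+|k|)^{-2}.
\end{equation}
Indeed, for $|k|\le1$ there are at most $C\theta^{2-d}/(\theta+|k|)$ terms, each at most $C/(\theta+|k|)$. For $|k|\ge1$ let $\rho$ be the length of the component of $p_\nu$ orthogonal to $k$. Both $p_\nu\cdot k$ and $\rho^2$ lie in intervals of length $C\theta$, so the sum is at most $C\theta^{1-d}\int\rho^{d-3}d\rho\le C\theta^{2-d}$. Here we use $d\ge4$. For $|k|>3$ the sum is empty.

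The operator $\jb\xi^{-1}e^{i\xi\cdot P}\Pi$ has level $\theta^2$. By Minkowski's inequality it therefore suffices to treat $w\Pi_0$, where $w=h\dv r$ and $w,r=O(h^s)$ in $L^2\cap L^\infty$. Let $\sR'$ be $w$ times the sum in \eqref{dec}. The errors are acceptable, since $h+h^s\theta\le2\eta T^s$.

Let $\varphi_Q^+(t)$ be a cutoff at scale $\tau$ which equals $1$ on $\operatorname{supp}\varphi_Q$, and put
\[
\Pi_Q=\theta\eta'^{-1/2}\chi(P')\varphi_Q^+\one_{[-\eta',\eta']}(\tH).
\]
By \eqref{conj}, $\|\tH^j\varphi_Q^+\one_{[-\eta',\eta']}(\tH)\|\le C\theta^{2j-1}\eta'^{1/2}$. Also $H\chi=\chi(\tH-2\mathcal H)\tH+O(h^s)$, and $\chi\mathcal H$ is bounded. Thus $\Pi_Q$ has level $\theta^2$. The squared norm to be estimated is at most
\[
C\eta'\theta^{-2}\sum_Q\sum_{\nu\sim Q}\|\Pi_Q^*w\varphi_QG_{Q\nu}\|_2^2 .
\]
Apply \eqref{dec} to $\Pi_Q$. Its error term contributes at most $C\theta^4h^{2s-d}$ to the double sum, by the first bound in \eqref{tubes}. By the second bound and \eqref{count}, its main term contributes at most
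\[
C\theta^4h^{-d}\sum_{Q,Q'}\big\|(\theta+|P|)^{-1}(w\varphi_Q\varphi_{Q'})\big\|_{L^2}^2\le C\theta^4h^{-d}\|r\|_{L^2}^2 .
\]
Here we used $w=h\dv r$ and $h\nabla\varphi_Q=O(\theta^2)$. This proves the lemma.
\end{proof}

\subsection{The commutator estimate}\label{seccomm}

\begin{prop}\label{core}
If $c_0$ is small and $\Pi$ has level $\eta\in[h,1]$, then
\[
\Pi^*[H,P]\Pi=A+O(\eta T^s),\qquad\|A\|_2^2\le C\eta^2\sN .
\]
\end{prop}

\begin{proof}
We have
\begin{equation}\label{force}
[H,P]=ih\nabla W_h+(W-W_h)P-P(W-W_h),
\end{equation}
so $\Pi^*[H,P]\Pi=O(h^s)$ and we may assume that $\eta$ is small. Write $A\in\mathfrak B$ if $\|A-A'\|\le C$ for some $A'$ of rank at most $C\sN$. Write $A\in\mathfrak I$ if $\|A-A'\|_2^2\le C\sN$ for such an $A'$. Then $\mathfrak I\subset\mathfrak B$, and $\mathfrak I$ is stable under multiplication by $\mathfrak B$. Since $\Pi^*[H,P]\Pi=O(\eta)$, it suffices to show that this operator lies in $\eta\mathfrak I+O(\eta T^s)$.

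\emph{Step 1.} Let $\Lambda=\jb{\tH/\eta}$ and $\pi_j=\one_{[2^j,2^{j+1})}(\Lambda)$. Let $G=\Op(\beta(W_h,p'))$. Conjugation as in \eqref{conj} turns $[\tH,G]$ into $-ih\dot X(t)$, which vanishes for $|t|>6$. By Plancherel's theorem and Proposition~\ref{holder}, for $\tau\le1$,
\[
\int_{|\omega|\le1/\tau}\|\mathcal F\dot X(\omega)\|_2^2\,d\omega\le C\tau^{-2}\int\|X(t+\tau)-X(t)\|_2^2\,dt\le Ch^{1-d}\tau^{2s-2}.
\]
It follows that
\begin{equation}\label{blocks}
\|\pi_j[\tH,G]\pi_i\|_2^2\le C\eta^2\sN\,2^{\min(i,j)+(2-2s)\max(i,j)} .
\end{equation}
Summing, and using $s>3/4$, we obtain the first of the bounds
\begin{equation}\label{HS}
\|\eta^{-1}\Lambda^{-1/2}[\tH,G]\Lambda^{-1/4}\|_2^2\le C\sN,\qquad\|[\Lambda^{1/2},G]\Lambda^{-1/2}\|_2^2\le C\sN .
\end{equation}
The second follows from the first, because $|\jb\omega^{1/2}-\jb{\omega'}^{1/2}|\le|\omega-\omega'|\jb\omega^{-1/2}$.

\emph{Step 2.} Choose cutoffs $\chi_n(p')$, $n\ge0$, equal to $1$ for $|p'|\le c/4$ and supported in $|p'|\le c/2$. We require that $\chi_{n+1}=1$ within distance $c2^{-n-5}$ of the support of $\chi_n$, and that $\partial^\alpha\chi_n=O(2^{n|\alpha|})$. Put $J_n=\chi_nJ$. Constants denoted $C_n$ grow at most exponentially in $n$. Lemmas~\ref{inter} and~\ref{bil} give
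\[
(\tH+i\eta)J_n\Pi=B_n+O(C_n\eta),\qquad B_n=[\tH,\chi_n]J_{n+1}\Pi+\chi_n\sR_n'=O(C_nh^s).
\]
Let $2^{j_1}\sim\eta^{-1/2}$. Put $A_{nj}=\pi_j(\tH+i\eta)^{-1}B_n$ for $j\le j_1$, and $A_{nj}=0$ otherwise. For $j>j_1$ we have $h^s/\eta\le C2^{(2-2s)j}$. Therefore
\begin{equation}\label{Aj}
\pi_jJ_n\Pi=A_{nj}+O(C_n2^{-(2s-1)j})\qquad\text{for all }j .
\end{equation}
In particular $\|A_{nj}\|\le C_n$. Lemma~\ref{bil} also gives
\begin{equation}\label{Rj}
\|\pi_j\chi_n\sR_n'\|_2^2\le C_n2^j\eta^2\sN\,\eta^{2s-3/2}\qquad(j\le j_1).
\end{equation}

Let $\sN_j=2^{-(2s-1)j}\sN$ and $a_n=\max_j\|A_{nj}\|_2^2/\sN_j$. In $\|A_{nj}\|_2^2=\Tr A_{nj}^*\pi_j(\tH+i\eta)^{-1}B_n$, insert $\sum\pi_i$ in front of $J_{n+1}\Pi$, and use \eqref{Aj} for $i>j$. By \eqref{blocks}, the terms which contain $A_{n+1,i}$ contribute at most
\[
C_n\sum_{i>j}2^{-j/2+(1-s)i}\sN^{1/2}(a_{n+1}\sN_i)^{1/2}\le C_n\sN_ja_{n+1}^{1/2},
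\]
where the sum converges because $s>3/4$. By \eqref{blocks} and \eqref{Rj}, all other terms contribute at most $C_n\sN_j^{1/2}\|A_{nj}\|_2$. Hence $a_n\le C_n(1+a_{n+1}^{1/2})$. The operators $\pi_j[\tH,\chi_n]$ are Hilbert--Schmidt, which gives the crude bound $a_n\le C_nh^{-C}$. Iterating the recursion indefinitely, we conclude that each $a_n$ is bounded independently of $h$ and $\eta$.

Since $2s-1>1/2$, \eqref{Aj} now shows that $\Lambda^{1/4}J_n\Pi\in\mathfrak B$. Insert this for $n+1$ into $B_n$. Then \eqref{HS} and \eqref{Rj} give $\Lambda^{1/2}\sum_jA_{nj}\in\mathfrak I$, so that
\begin{equation}\label{half}
\Lambda^{1/2}J_n\Pi\in\mathfrak B\qquad(n=0,1).
\end{equation}
For any $\sR\in\mathfrak R$ we deduce that
\begin{equation}\label{Rgood}
\Pi^*J_0^*\sR\Pi=(J_1\Pi)^*\chi_0\sR\Pi\in\eta\mathfrak I+O(\eta T^s).
\end{equation}
To see this, insert $\sum\pi_j$. For $j\le j_1$ use \eqref{half} and the bound \eqref{Rj}, which holds equally for $\sR$. By \eqref{Aj} the remaining terms are $O(\eta^{1/4}h^s)$.

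\emph{Step 3.} Write $1=\vartheta_\infty(p)+\sum_\nu\vartheta_\nu(p)$. Here $\vartheta_\infty$ vanishes near the unit sphere, and each of the finitely many $\vartheta_\nu$ is supported within $c/10$ of a point of the sphere. For small $c_0$, ellipticity and $[W,\vartheta_\infty(P)]=O(h^s)$ give $\jb P\vartheta_\infty(P)\Pi=O(\eta+h^s)$. So this part contributes $O(\eta T^s)$. By \eqref{force}, and taking adjoints, it remains to treat $\vartheta_\nu(P)P(W-W_h)$ and $\vartheta_\nu(P)h\nabla W_h$.

We may take as $e_1$ any unit vector within $c/10$ of the centre of $\vartheta_\nu$. Then $\vartheta_\nu(P)=J_0^*\Op(\vartheta_\nu/b)+O(h^s)$, so \eqref{Rgood} covers the first operator. For the second it suffices to consider derivatives $\partial_j$ orthogonal to $e_1$, since for two different axes these directions span $\R^d$. Put $G_1=P_j\chi_1(P')$ and $G_2=-i\Op(\vartheta_\nu(\mu,p'))$. On the support of the symbol of $G_2$, the leading symbol of $[\tH,G_1]$ is $ih\partial_jW_h/(2\mu)$. Since $b^2=2\mu$ when $p_1=\mu$, \eqref{calc} gives
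\[
\Op(\vartheta_\nu/b)\,h\partial_jW_h\in[\tH,G_1]G_2J_0+O(h^s)H+\mathfrak R .
\]
The second term is negligible and the third is covered by \eqref{Rgood}. The first contributes
\[
(\Lambda^{1/2}J_0\Pi)^*\,\big(\Lambda^{-1/2}[\tH,G_1]\Lambda^{-1/2}\big)\,\big(\Lambda^{1/2}G_2\Lambda^{-1/2}\big)\,\Lambda^{1/2}J_0\Pi ,
\]
which lies in $\eta\mathfrak I$ by \eqref{HS} and \eqref{half}.
\end{proof}

\subsection{The periodic model problem}\label{model}

Until the end of Section~\ref{sec4} we assume that $s\in[1,2]$ and $d\ge2$, or that $3/4<s<1$ and $d\ge4$. Let $V$ be $10\Z^d$-periodic. Let $H$ denote the Floquet fibres $h^2(-i\nabla+k)^2+V$ on the torus $\mathbb T=\R^d/10\Z^d$, and let $P=h(-i\nabla+k)$. We write $\mathcal T$ for $(2\pi h)^d$ times the mean of the trace over the quasi-momentum $k$, and put
\[
\mathcal E_V[\phi,\varphi]=\mathcal T[\varphi\,\phi(H)]-\int_{\mathbb T\times\R^d}\varphi(x)\phi(p^2+V(x))\,dx\,dp .
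\]
With $T=h/\eta$ as before, set
\[
e(\eta)=T^{2s}\quad(s\le1),\qquad e(\eta)=T^{2+(s-1)/2}+h^2\eta^{-1/2}\quad(s>1).
\]

\begin{thm}\label{modelthm}
There is $c_1>0$ with the following property. Suppose that $\|V+1\|_{\mathcal C^s}\le c_1$, $h\le\eta\le1$ and $\phi=\phi_0(\cdot/\eta)$, where $\phi_0$ lies in a bounded subset of the Schwartz space. Then, for periodic $\varphi$,
\[
\mathcal T[\one_{[-\eta,\eta]}(H)]\le C\eta,\qquad|\mathcal E_V[\phi,\varphi]|\le C\|\varphi\|_{\mathcal C^s}\,\eta\,e(\eta).
\]
\end{thm}

\begin{proof}
We decrease $c_1$ finitely many times in the proof.

\emph{Step 1: the sum rule.} For the moment we only assume that $\phi_0'$ is a Schwartz function and $\phi_0(+\infty)=0$. Let $E_i$ be the eigenvalues of $H$, and let $\Phi$ be the primitive of $\phi$ which vanishes at $+\infty$. The function $\Tr\Phi(H)$ is periodic in $k$, and
\[
h^{-2}\Delta_k\Tr\Phi(H)=2d\Tr\phi(H)+4\sum_{i,j}|P_{ij}|^2\frac{\phi(E_i)-\phi(E_j)}{E_i-E_j}.
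\]
The mean of this over $k$ is zero. Hence
\begin{equation}\label{sumrule}
h\partial_h\mathcal E_V[\phi,1]=\mathcal T[d\phi(H)+2P^2\phi'(H)]=\mathcal S,
\end{equation}
where $\mathcal S$ is the mean of $(2\pi h)^d\sum_{i,j}|[H,P]_{ij}|^2\,\mathsf k(E_i,E_j)$ and
\[
\mathsf k(E,E')=\frac{\phi'(E)+\phi'(E')-2\frac{\phi(E)-\phi(E')}{E-E'}}{(E-E')^2}=\int_0^1u(1-u)\phi'''(uE+(1-u)E')\,du .
\]
The two expressions show that
\begin{equation}\label{kbound}
|\mathsf k(E,E')|\le C_N\eta^{-1}(\eta+|E|+|E'|)^{-2}(1+\min(E,E')_+)^{-N}.
\end{equation}
By the leading order Weyl law, $\mathcal E_V[\phi,1]\to0$ as $h\to0$ with $\eta$ fixed. Put $s'=\min(s,1)$. Using only \eqref{force} and \eqref{kbound}, and integrating \eqref{sumrule} from $0$, we get for every periodic $V$ the crude bound
\begin{equation}\label{crude}
|\mathcal E_V[\phi,1]|\le Ch^{2s'}\eta^{-C}(1+\|V\|_{\mathcal C^{s'}})^C .
\end{equation}

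\emph{Step 2: $|\mathcal S|\le Ce(\eta)$ for $s\le1$.} Put $\Pi_\eta=\one_{[-\eta,\eta]}(H)$ and $n(\eta)=\sup_{\eta\le\eta'\le1}\mathcal T[\Pi_{\eta'}]/\eta'$. Then
\[
\mathcal T\big[|\Pi_\eta[H,P]\Pi_\eta|^2\big]\le C\eta^3T^{2s}(1+n(\eta)).
\]
For $s=1$ this holds because $[H,P]=O(h)$. For $s<1$, take a partition of unity $\sum\varphi_i^2=1$ on unit balls of $\mathbb T$. Identify the fibre with the quasi-periodic functions, and apply Proposition~\ref{core} to $\varphi_i\Pi_\eta$, with $W$ a cutoff of $V+1$.

Split $\mathcal S$ according to the dyadic size $\eta'$ of $\eta+|E_i|+|E_j|$. The terms with $\eta'\le1$ are bounded by the last estimate, and the others by \eqref{force}. With \eqref{kbound} we obtain
\[
|\mathcal S|\le C\eta^{-1}\sum_{\eta\le\eta'\le1}\eta'(h/\eta')^{2s}(1+n(\eta))\le CT^{2s}(1+n(\eta)).
\]
Choose $\phi_0$ with $\one_{[-1,1]}\le-\phi_0'\le\one_{[-2,2]}$. Since $(P^2)_{ii}\ge1/2$ for $|E_i|\le1/4$, \eqref{sumrule} gives $n(\eta)\le C+CT^{2s}n(\eta)$. Thus $n(\eta)\le C$ for $\eta\ge C'h$, and hence for $\eta\ge h$. This proves the first assertion for all $s$, and $|\mathcal S|\le Ce(\eta)$ for $s\le1$.

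\emph{Step 3: the bound $|\mathcal S|\le Ce(\eta)$ implies the theorem.} Integration of \eqref{sumrule} gives $|\mathcal E_V[\phi,1]|\le Ce(\eta)$. We must gain a factor $\eta$ and insert the weight. By Trotter's formula, for a bounded real function $u$, the function $\mu\mapsto e^{it(H+\mu u)}$ has Fourier support in $t[\inf u,\sup u]$. The same is true of $e^{it(p^2+V+\mu u)}$.

Suppose first that $\hat\phi_0$ is supported in $\frac12\le|t|\le2$. Then $F(\mu)=\mathcal E_{(1+\mu)V}[\phi,1]$ has Fourier support in an annulus of size $1/\eta$. So $F=K(\cdot/\eta)*F'$ with a fixed Schwartz function $K$. Writing the potential as $H-P^2$, we get from \eqref{sumrule}
\[
(1+\mu)F'(\mu)=\mathcal E_{(1+\mu)V}\big[E\phi'(E)+\tfrac d2\phi(E),1\big]-\tfrac12\mathcal S .
\]
This is $O(e(\eta))$ for $|\mu|\le c_1$. The rest of the convolution is $O(\eta^Nh^{2s'})$, by an integration by parts and \eqref{crude}. Therefore $|\mathcal E_V[\phi,1]|\le C\eta e(\eta)$.

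Next let $\varphi$ be real with $\|\varphi\|_{\mathcal C^s}\le1$. The function $\mu\mapsto\mathcal E_{V+\mu\varphi}[\phi,1]$ has bandwidth $C/\eta$, and its derivative at $0$ is $\mathcal E_V[\phi',\varphi]$. Bernstein's inequality, with the tails treated as before, gives $|\mathcal E_V[\eta\phi',\varphi]|\le C\eta e(\eta)$. This is the theorem for test functions with Fourier support in an annulus. For $\eta=1$ and Fourier support in $[-2,2]$, Bernstein's inequality and \eqref{crude} suffice.

A general $\phi$ is a sum of such functions at the dyadic scales $\eta'\in[h,1]$, with coefficients $O(\min\{\eta/\eta',(\eta'/\eta)^N\})$, and of a term $O(T^N\jb{E/\eta}^{-N})$. The last term is controlled by the first assertion. Summation proves the theorem, in particular for $s\le1$.

\emph{Step 4: $|\mathcal S|\le Ce(\eta)$ for $s>1$.} Here $[H,P]=ih\nabla V$. Let $u$ be the mollification of $\nabla V$ at scale $r=T^{1/2}$. Then $u-\nabla V=O(r^{s-1})$ and $[H,u]=O(h/r)\jb P$. With $\varpi(E)=\jb{E/\eta}^{-2}\jb E^{-N}$ we have $\mathcal T[\varpi(H)]\le C\eta$ and
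\[
|\mathsf k(E,E')|+\eta\,\frac{|\mathsf k(E,E')-\mathsf k(E,E)|}{|E-E'|}\le C\eta^{-3}(\varpi(E)+\varpi(E')).
\]
Replace $\nabla V$ by $u$, and then $\mathsf k(E_i,E_j)$ by $\mathsf k(E_i,E_i)$. The Cauchy--Schwarz inequality gives
\[
\mathcal S=\tfrac16h^2\,\mathcal T[|u|^2\phi'''(H)]+O(T^2r^{s-1}+T^3/r).
\]
By the theorem for $s=1$, the first term equals its phase space integral up to $O(T^4/r)$. That integral is $O(h^2)$, by integration by parts in $|p|$. So $|\mathcal S|\le Ce(\eta)$, and Step~3 applies.
\end{proof}

\section{Towards a proof of the main theorem}\label{sec4}

\subsection{Localisation of traces}

\begin{lemma}\label{local}
Let $\mathsf H$ be self-adjoint and bounded below in $L^2(\R^d)$. Suppose that it acts as $P^2+V$ on $C_0^\infty(B(0,4))$, where $|V|\le2$ on this ball. Let $\varphi\in C_0^\infty(B(0,1))$ be real and $h\le h_0$. Then $\Tr[\varphi g_\gamma(\mathsf H)\varphi]\le Ch^{-d}$. If in addition $\|V+1\|_{\mathcal C^s(B(0,4))}$ is small enough, then
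\[
\Big|\Tr[\varphi g_\gamma(\mathsf H)\varphi]-\frac1{(2\pi h)^d}\int\varphi^2g_\gamma(p^2+V)\,dx\,dp\Big|\le Ch^{\min(1+\gamma,2s)-d},
\]
with an extra factor $\log(2+1/h)$ if $2s=1+\gamma$. The constants depend only on $d,s,\gamma,h_0$ and finitely many derivatives of $\varphi$.
\end{lemma}

\begin{proof}
Extend $V$ from $B(0,3)$ to a periodic potential with comparable bounds. Let $H$ be a Floquet fibre, acting on quasi-periodic functions, and put $G=(H-z)^{-1}$ and $\mathsf G=(\mathsf H-z)^{-1}$. Take $\chi,\chi'\in C_0^\infty(B(0,3))$ with $\chi'=1$ on $B(0,2)$ and $\chi=1$ near $\operatorname{supp}\chi'$. The identity $\mathsf G\varphi=\chi G\varphi-\mathsf G[H,\chi]G\varphi$ and its adjoint for $\chi'$ give
\[
\varphi(\mathsf G-G)\varphi=-\varphi G[H,\chi']\,\mathsf G\,[H,\chi]G\varphi .
\]
Inserting nested cutoffs $\chi_i$, we write $[H,\chi]G\varphi$ as a product of $N$ factors $\pm[H,\chi_i]G$ and $\varphi$. Here $[H,\chi_i]=O(h)\jb P$.

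Let $|z|\le C\eta$ with $\eta\le1$, and split $G$ at a fixed large energy. By Theorem~\ref{modelthm}, the low energy part of $\jb PG$ has squared Hilbert--Schmidt norm at most $C\eta h^{-d}|\im z|^{-2}$ in the mean over $k$. For $\eta\sim1$ this only needs $|V|\le2$. The high energy part is bounded and has $\|\cdot\|_{2d}\le Ch^{-1/2}$. So for $N\ge d$ the mean of $\|[H,\chi]G\varphi\|_2^2$ is at most $C(h/|\im z|)^{2N}\eta h^{-d}$. For $\phi=\phi_0(\cdot/\eta)$ with $\phi_0\in C_0^\infty(\R)$, the Helffer--Sj\"ostrand formula gives, in the mean,
\begin{equation}\label{loc}
\|\varphi(\phi(\mathsf H)-\phi(H))\varphi\|_1\le C_NT^{2N}\eta h^{-d}.
\end{equation}
If $\eta$ is large and $\phi_0$ is supported in $[-2,-\frac12]$, then $\phi(H)=0$ and $\jb PG=O(\eta^{-1/2})$ for the relevant $z$. The same argument gives $\|\varphi\phi(\mathsf H)\varphi\|_1\le C_N(h^2/\eta)^N$. Together with \eqref{loc} for $\eta=1$, this proves the first assertion.

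For the second we may assume $h\le1$. Write $g_\gamma=\sum_{\eta\ge h}\eta^\gamma\phi_0(\cdot/\eta)+g$, where $\eta$ is dyadic, $\phi_0$ is supported in $[-2,-\frac12]$, and $|g|\le h^\gamma\phi_1(\cdot/h)$ with $\phi_1\in C_0^\infty(\R)$. By Theorem~\ref{modelthm} and \eqref{loc}, the error is at most
\[
Ch^{-d}\Big(h^{1+\gamma}+\sum_{h\le\eta\le1}\eta^{1+\gamma}e(\eta)\Big),
\]
which has the stated size.
\end{proof}

\subsection{Proof of the upper bounds}

\begin{proof}[Proof of Theorems~\ref{main}(i) and~\ref{main2}(i)]
Under the hypotheses of Theorem~\ref{main}(i) we have $\kappa=1+\gamma<2s$, and $s\ge1$ if $d\le3$. So it suffices to prove Theorem~\ref{main2}(i). Writing $V$ for $\widetilde V$ near $\mathcal K$, define
\begin{align*}
v&=|V|+h^{\frac{2s}{2+s}},&\rho&=v^{1/s}&&(s\le1),\\
v&=|V|+(h\rho^{s-1})^{2/3},&\rho&=|V|^{\frac1s}+|\nabla V|^{\frac1{s-1}}+h^{\frac2{2+s}}&&(s>1).
\end{align*}
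In both cases $v\le2\rho^s$ and $v^{3/2}\ge h\rho^{s-1}$. Put $r=\epsilon v\rho^{1-s}$ with a small fixed $\epsilon$. The H\"older condition shows that $\rho$, $v$ and $r$ vary by bounded factors on $B(x,4r(x))$. It also shows that
\[
y\mapsto v(x)^{-1}\big(V(x+r(x)y)-V(x)\big)
\]
has norm at most $C\epsilon^{\min(s,1)}$ in $\mathcal C^s(B(0,4))$.

As $r$ is slowly varying, \cite[Theorem 1.4.10]{Ho} provides a partition of unity $\varphi_\infty^2+\sum\varphi_j^2=1$ of the following kind. The function $\varphi_\infty$ is fixed and vanishes on $\mathcal K$. The other functions satisfy $\varphi_j\in C_0^\infty(B(x_j,r_j))$ and $\partial^\alpha\varphi_j=O(r_j^{-|\alpha|})$, where $r_j=r(x_j)$. These balls have bounded overlap, and $B(x_j,4r_j)$ lies within distance $\nu$ of $\mathcal K$.

An eigenfunction $u$ with non-positive eigenvalue satisfies
\begin{equation}\label{agmon}
\int V\varphi^2|u|^2\le h^2\int|\nabla\varphi|^2|u|^2
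\end{equation}
for every real cutoff $\varphi$. Neumann bracketing gives $\Tr g_\gamma(H_h)\le Ch^{-d}$. Hence $\varphi_\infty$ contributes $O(h^{2-d})$.

Rescale $B(x_j,r_j)$ to the unit ball and divide the operator by $v_j=v(x_j)$. The new semiclassical parameter is $h_j=h/(r_jv_j^{1/2})\le1/\epsilon$. There are three cases.
\begin{itemize}
\item If $V(x_j)\le-v_j/2$, we divide by $|V(x_j)|$ instead and use the second part of Lemma~\ref{local}.
\item If $|V(x_j)|<v_j/2$, then $h_j\sim1$ and we use the first part.
\item If $V(x_j)\ge v_j/2$, the first part and \eqref{agmon} bound the rescaled trace by $Ch_j^{2-d}$.
\end{itemize}
In each case $\varphi_j$ contributes at most $Cv_j^\gamma h_j^{\kappa-d}$ to the remainder, apart from the stated logarithm. The sum of these contributions is at most
\[
Ch^{\kappa-d}\int v^a\rho^{\kappa(s-1)}\,dx,\qquad a=\gamma+\tfrac12(d-3\kappa)\ge\tfrac12(d-3-\gamma)>-1,
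\]
where the integral is over a fixed bounded set.

On a ball of radius $\epsilon\rho$, the mean of $v^a$ is at most $C\rho^{sa}$. This is clear if $a\ge0$ or if $v\sim\rho^s$ on the ball. In the remaining case $s>1$, and a fixed directional derivative of $V$ has size $\rho^{s-1}$ throughout the ball. The claim then follows from $a>-1$ by integrating in that direction. So the integral is at most $C\int\rho^{sa+\kappa(s-1)}dx$. The exponent equals $\frac12(s(d+2\gamma)-\kappa(2+s))\ge0$, and $\rho$ is bounded. This completes the proof.
\end{proof}

\section{Optimality of the exponents}\label{sec5}

\subsection{Large eigenvalue clusters below $3/4$}

\begin{prop}\label{cluster}
Let $d\ge3$ and $0<s<3/4$. There is $\delta_0>0$ such that the following holds for every $\delta'>0$ and all sufficiently small $h$. There are a real $W\in C_0^\infty(B(0,2))$ with $\|W\|_{\mathcal C^s}\le h^{\delta_0}$, a number $E\in[1,2]$, and a subspace of $H_0^2(B(0,2))$ of dimension at least $h^{1-d+\delta'}$ on which
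\[
\|(P^2+W-E)u\|\le h^{11/10}\|u\| .
\]
\end{prop}

The potential will consist of narrow wells along many spheres. The wells which cross a given sphere shift the energy of a state on it, by an amount depending on its velocity $v$. We cancel this shift by modulating the wells, with the help of the next lemma.

Let $\mathsf h_k$ be the normalised Hermite functions. For $q\in\{Y,Y^3-3Y\}$ and $\sigma\in\R^d$ with $\sigma\cdot e_1\notin2\Z$, put
\[
\Gamma_{q,\sigma}(v)=\sum_{k\in\{0,2,4\}}\frac{4(k-1)\jb{\mathsf h_k,q\mathsf h_1}^2}{(\sigma\cdot v)^2-4(k-1)^2}.
\]

\begin{lemma}\label{jets}
For every $M$ there are finitely many $\Gamma_i=\Gamma_{q_i,\sigma_i}$, numbers $\alpha_i>0$ and real linear functionals $\Lambda_i$ on $M$-jets at $v=e_1$ such that, as jets,
\[
\sum\alpha_i\Gamma_i=0,\qquad\sum\Lambda_i(f)\Gamma_i=f\quad\text{for all }f .
\]
Moreover, $1$ and the numbers $\sigma_i\cdot e_1$ are rationally independent.
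\end{lemma}

\begin{proof}
The residue of $\Gamma_{q,\sigma}$ at $\sigma\cdot v=2$ is $\jb{\mathsf h_2,q\mathsf h_1}^2-\jb{\mathsf h_0,q\mathsf h_1}^2$. It equals $1/2$ for $q=Y$ and $-9/8$ for $q=Y^3-3Y$. Let $\Lambda\ne0$ be a real functional on jets, whose highest order part is $\mathsf p(\partial_v)$, of degree $m$. Let $\sigma$ approach a point of the hyperplane $\sigma\cdot e_1=2$ at which $\mathsf p\ne0$. Then $\Lambda(\Gamma_{q,\sigma})$ is asymptotic to the residue times $(-1)^mm!\,\mathsf p(\sigma)(\sigma\cdot e_1-2)^{-m-1}$, so it takes both signs.

The convex cone generated by these jets is therefore the whole space. Finitely many of them generate it, and this persists under small changes of the $\sigma_i$. All assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cluster}]
Fix a small $\delta>0$ and define $\theta$ and the other parameters by
\[
\lambda=\theta^{-\delta},\qquad\epsilon=\lambda^{-1/3},\qquad\omega=\theta/\lambda,\qquad\ell=\omega^2,\qquad h=\theta\ell,\qquad E=1+3\theta^2 .
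\]
Apply Lemma~\ref{jets} with an integer $M\ge9/\delta$, so that $\epsilon^M\le\theta^3$. Constants may depend on $\delta$.

\emph{Step 1: the potential.} Write $x=(z,x')\in\R^2\times\R^{d-2}$. The centres are the points $c\in\lambda^{10}\theta\Z^2$ of the $z$-plane with $|c|\le1/\lambda$. Put
\[
\Phi_c=\tfrac12(|x|^2-1)-c\cdot z,\qquad\Omega_c=\{|\Phi_c|<3\omega,\ |x'|<3/\lambda\},\qquad S(x)=\{c:x\in\Omega_c\}.
\]
The level set $\Phi_c=t$ is the sphere about $c$ of radius $\rho(t)=(1+|c|^2+2t)^{1/2}$. On $\Omega_c$ we have $|z|=1+O(1/\lambda)$. If $c,c'\in S(x)$, then $|(c-c')\cdot z|\le6\omega$. In particular $S(x)$ has at most $1/\theta$ elements.

We express vectors $v$ at $x$ in the frame which consists of the angular direction of $z$, the radial direction of $z$, and the $x'$-axes. Thus $e_1$ is the angular direction. For $\sigma_i=(\sigma_{i1},\sigma_{i2},\sigma_i')$ let
\[
\Theta_i=\Big\lfloor\frac{\sigma_{i1}\theta^2}{2h}\Big\rfloor\arg z+\frac{\theta^2}{2h}\big(\sigma_{i2}|z|+\sigma_i'\cdot x'\big).
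\]
Then $2h\theta^{-2}v\cdot\nabla\Theta_i=\sigma_i\cdot v+O(1/\lambda)$ for bounded $v$. Let $\chi\in C_0^\infty((-2,2))$ equal $1$ on $[-1,1]$, and define
\begin{align*}
W(x)&=\theta^2\chi(\lambda|x'|)\sum_c\xi_c\,\chi(\Phi_c/\omega)\sum_{j\in\Z}(-1)^jU_c(\Phi_c/\ell-j\lambda,x),\\
U_c(Y,x)&=\chi(4Y/\lambda)\Big(Y^2+2\sum_ia_{ci}(x)q_i(Y)\cos\Theta_i(x)\Big).
\end{align*}
The signs $\xi_c=\pm1$ and the real amplitudes $a_{ci}=O(\epsilon)$ on $\Omega_c$ will be chosen later. We call the amplitudes and the cutoffs $\chi(\lambda|x'|)\chi(\Phi_c/\omega)$ slow. In Steps~2--4, bounds for slow functions include their derivatives $(\omega\partial_x)^\alpha$.

\emph{Step 2: the equation near one sphere.} Fix $c$ and $j$ with $\xi_c(-1)^j=1$ and $|t|\le\omega/2$, where $t=j\lambda\ell$. Put $Y=(\Phi_c-t)/\ell$ and $r=|x-c|$. Let $\mathring x$ be the radial projection of $x$ from $c$ onto the sphere $\Phi_c=t$. Define the integer
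\[
L=\lfloor\rho(0)/h\rfloor+j\lfloor\lambda\ell/(h\rho(0))\rfloor .
\]
As a function of $t$ it is affine, and $hL-\rho(t)=O(\omega^2)$ for $|t|\le3\omega$.

Take an oriented plane within distance $1/(8\lambda)$ of the $z$-plane, with orthonormal basis $e,e'$. Put
\[
\mathcal Y=\big((e+ie')\cdot(x-c)/r\big)^L,\qquad v(x)=P\mathcal Y/\mathcal Y .
\]
This spherical harmonic is $O(\theta^\infty)$ at distance more than $1/(8\lambda)$ from the corresponding great circle. Within distance $1/(4\lambda)$ of the circle, the complex vector field $v$ is smooth and equals $e_1+O(1/\lambda)$. It satisfies $v\cdot(x-c)=0$ and $(v\cdot\nabla)v=-(v\cdot v)(x-c)/r^2$. So on functions of $(x,v(x))$ the derivative along $v$ is
\[
\mathcal D=v\cdot\nabla_x-(v\cdot v)r^{-2}(x-c)\cdot\nabla_v ,
\]
written here in Cartesian components. With $b\in\Z^2$ and $n=(n_i)$ an integer vector, we seek a quasimode
\begin{equation}\label{ansatz}
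u=\mathcal Y\sum_{b,n}e^{i\Xi_{bn}(x)}\psi_{bn}\big(Y,\mathring x,v(\mathring x)\big),\qquad\Xi_{bn}=\pi\lambda^9\theta\ell^{-1}b\cdot z+\sum_in_i\Theta_i ,
\end{equation}
cut off to $|Y|\le\lambda/4$ and to the above neighbourhood of the circle.

We describe the potential in these variables. The centre $c$ contributes $\theta^2U_c$, without cutoffs. For $c'=c+\lambda^{10}\theta b'\ne c$, expand the sum over $j$ in a Fourier series in $\Phi_{c'}/\ell$. Only odd harmonics $m$ occur, with coefficients $O(\lambda^3|m|^{-N})$ for every $N$. Since $\Phi_{c'}=\Phi_c-(c'-c)\cdot z$, we have
\[
\xi_{c'}e^{i\pi m\Phi_{c'}/(\lambda\ell)}=\xi_c\xi_{c'}\,e^{i\pi mY/\lambda}e^{-i\pi m\lambda^9\theta b'\cdot z/\ell}.
\]
So this harmonic shifts $b$ by $-mb'\neq0$. We call such a term a \emph{jump}. We discard the harmonics with $|m|>\lambda$, which costs $O(\theta^\infty)$.

Let $\mathcal V$ be the operator on sequences $(\psi_{bn})$ which results from
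\[
\theta^{-2}\big(W+h^2L(L+d-2)r^{-2}-1\big)
\]
when $r^{-2}$ and the slow factors are replaced by their first order Taylor polynomials in $\ell Y$ at $\mathring x$. By the choice of $L$, the last two terms give $O(\lambda^{-2}\jb Y)$. Define
\[
\mathcal L=\big(-i\nabla\Phi_c\,\partial_Y+\ell\nabla\Xi_{bn}\big)^2+2h\theta^{-2}v\cdot\nabla\Xi_{bn}-2ih\theta^{-2}\mathcal D+\mathcal V-3 ,
\]
with coefficients evaluated at $\mathring x$. These formulas define $\mathcal L$ for all $\mathring x\in\Omega_c$ and all complex $v$ near $e_1$, independently of $j$ and of the plane. For real $v$, all terms except the one with $\mathcal D$ are symmetric in $\ell^2_{b,n}\otimes L^2(dY)$.

\emph{Step 3: perturbation theory.} Write $\mathcal L=\mathcal L_0+\mathcal L_1$, where
\[
\mathcal L_0=-\partial_Y^2+Y^2-3+\sum_in_i\sigma_i\cdot v\quad(b=0),\qquad\mathcal L_0=2\pi\lambda^9v\cdot b\quad(b\ne0).
\]
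Let $\psi^{(0)}$ be $\mathsf h_1$, placed at $(b,n)=(0,0)$. For $1\le k\le M$ solve
\begin{equation}\label{RS}
\mathcal L_0\psi^{(k)}=-\mathcal L_1\psi^{(k-1)}+\sum_{l=1}^kG^{(l)}\psi^{(k-l)},\qquad\sum_{l=0}^k\jb{\psi^{(l)},\psi^{(k-l)}}=0\quad\text{for real }v .
\end{equation}
The scalar $G^{(k)}(\mathring x,v)$ is determined by solvability at $(0,0)$. The second equation determines a real multiple of $\psi^{(0)}$.

Each of these finitely many steps contains at most one jump. So only modes with $|n|\le C$, $|b|\le1/\theta$ and $|b\cdot z|\le C\lambda^{-10}$ occur, and for them $\ell\nabla\Xi_{bn}=O(1)$. These $b$ lie in a narrow strip in the angular direction. Hence
\begin{equation}\label{strip}
|v\cdot b|\ge|b|/2,\qquad\sum_{b\ne0}|b|^{-1}\le C\log(1/\theta).
\end{equation}
For $b=0$, rational independence makes $\mathcal L_0$ invertible on Schwartz functions, apart from the kernel $\psi^{(0)}$, when $v$ is in a fixed small complex neighbourhood of $e_1$.

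The part of $\mathcal L_1$ without jumps is $O(1)$ for $b\ne0$. For $b=0$ it is the modulation $2\sum a_{ci}q_i\cos\Theta_i$ plus $O(\epsilon^3)$, because $h\theta^{-2}\omega^{-1}=1/\lambda=\epsilon^3$. Here and below the bounds are in Schwartz seminorms in $Y$, for functions holomorphic in $v$, and each step uses finitely many derivatives. The jumps by a given vector have total size $O(\lambda^3)$. By \eqref{strip} and induction,
\begin{equation}\label{psik}
G^{(k)}=O(\epsilon^k),\qquad\psi^{(k)}_{0n}=O(\epsilon^k),\qquad\psi^{(k)}_{bn}=O(\epsilon^k\lambda^{-5}|b|^{-1})\quad(b\ne0).
\end{equation}
The sums $\psi=\sum\psi^{(k)}$ and $G_c=\sum G^{(k)}$ therefore satisfy $(\mathcal L-G_c)\psi=O(\lambda^3\epsilon^M)$ in each mode.

For real $v$ the function $G_c$ is real. Indeed, with a formal parameter $\tau$, equations \eqref{RS} say that $(\mathcal L_0+\tau\mathcal L_1)\psi=G\psi$ and $\|\psi\|^2=1$ up to order $M$. Thus $\im G=-\tau h\theta^{-2}\mathcal D\|\psi\|^2=0$ to that order. Computing the second order term of the modulation gives
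\[
G_c=\sum_ia_{ci}^2\Gamma_i(v)+\mathcal N_c,\qquad\mathcal N_c=O(\epsilon^3).
\]

\emph{Step 4: choice of the amplitudes.} At a point $x$, the function $\mathcal N_c$ is a polynomial in the products $\xi_c\xi_{c'}$ and in finitely many derivatives of the $a_{c'i}$ at $x$, where $c'\in S(x)$. Suppose that the amplitudes of $c'$ change by at most $\Delta_{c'}$ at $x$, together with sufficiently many derivatives $(\omega\partial)^\alpha$. Suppose also that $\xi_c\xi_{c'}$ changes by at most $\Delta_{cc'}$. Then $\mathcal N_c$, and any fixed number of its derivatives, changes by at most
\begin{equation}\label{dep}
C\epsilon^2\Delta_c+C\sum_{c'\in S(x),\,c'\ne c}\frac{\lambda^7\theta}{|c-c'|}\big(\Delta_{c'}+\Delta_{cc'}\big).
\end{equation}
To see this, expand \eqref{RS}. The terms without jumps give the first term. Every other term is a product of sums over paths in $b$ from $0$ to $0$. A jump has size $C\lambda^3|m|^{-2}$, and an arrival at $b\ne0$ gives a factor $C\lambda^{-9}/|b|$. There are at most twice as many jumps as such arrivals. So each visit to $b\ne0$ carries the weight $C\lambda^{-3}/|b|$, whose sum is small by \eqref{strip}.

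The amplitudes and the sign of $c'\ne c$ enter only through jumps by $mb'$. One endpoint of such a jump has $|b|\ge|b'|/2$, and it is determined by $m$ and the other endpoint. This gives the factor $\lambda^{-3}/|b'|=\lambda^7\theta/|c-c'|$ and proves \eqref{dep}.

The kernel in \eqref{dep} is symmetric, with row sums at most $C\lambda^{-3}\log(1/\theta)\le\epsilon^2$. Start from $a_{ci}=\epsilon\sqrt{\alpha_i}$ and apply $M$ times, simultaneously for all $c$, the map
\[
a_{ci}\mapsto\big(\epsilon^2\alpha_i-\Lambda_i(\mathcal N_c)\big)^{1/2}.
\]
The radicand is real and comparable to $\epsilon^2$. By \eqref{dep}, successive differences decrease by a factor $C\epsilon$. By Lemma~\ref{jets}, the $M$-jet of $G_c$ at $e_1$ is then $O(\epsilon^M)$. Hence
\begin{equation}\label{flat}
G_c=O(\theta^3)\qquad\text{for }|v-e_1|\le C/\lambda .
\end{equation}

\emph{Step 5: choice of the signs.} Let the signs be independent and uniformly distributed. The amplitudes are unchanged when all signs are reversed, so $W(x)$ has mean zero. It depends only on the signs in $S(x)$. Suppose one of these is reversed. Summing \eqref{dep} over $c\in S(x)$ at each iteration shows that the changes of all amplitudes at $x$ have sum at most $C$. So $W(x)$ changes by at most $C\theta^2\lambda^3$.

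We use McDiarmid's inequality \cite{McD}: if each of $n$ independent variables changes a function by at most $\Delta$, then a deviation $a$ from its mean has probability at most $2\exp(-2a^2/(n\Delta^2))$. Hence $|W(x)|>\theta^{3/2}\lambda^4$ has probability at most $2e^{-\lambda^2/C}$. For all signs we have $|\partial^\alpha W|\le C_\alpha\ell^{-|\alpha|}$. A union bound over a grid of mesh $\theta^4$ therefore yields signs with $\|W\|_\infty\le2\theta^{3/2}\lambda^4$. Interpolating with a derivative of high order $k$, we get
\[
\|W\|_{\mathcal C^s}\le C(\theta^{3/2}\lambda^4)^{1-s/k}\ell^{-s}\le\theta^{3/2-2s}\lambda^6 .
\]
Since $s<3/4$, this is at most $h^{\delta_0}$ with $\delta_0=(3-4s)/12$ when $\delta$ is small.

\emph{Step 6: the error.} Apply $P^2+W-E$ to \eqref{ansatz}. The cutoffs contribute $O(\theta^\infty)$. The terms omitted from $\theta^2\mathcal L$ are of four kinds:
\begin{itemize}
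\item the terms containing $h^2\Delta Y$ or $h^2\Delta\Xi_{bn}$;
\item two derivatives in the variables $(\mathring x,v)$, or one such derivative times $\nabla\Xi_{bn}$;
\item the errors of relative size $\ell|Y|$ from evaluating geometric coefficients at $\mathring x$;
\item the Taylor remainders in $\mathcal V$, which for slow factors have relative size $(\ell Y/\omega)^2$.
\end{itemize}
There is no mixed derivative in $Y$ and $\mathring x$, since $\mathring x$ is constant on rays from $c$. By \eqref{psik} and \eqref{flat}, the result is $\mathcal Y\sum_be^{i\Xi_{b0}}f_b+O(\theta^\infty)$, with $f_b=O(\theta^4\lambda^4\jb Y^{-1})$. At each point at most $C/\theta$ of the $f_b$ are non-zero.

These terms are almost orthogonal. Let $\partial$ generate the rotations about $c$ in the chosen plane; they preserve $|\mathcal Y|$ and $Y$. Each application of $\partial$ to $f_b$ costs at most $C\theta/\ell$. On the common support of $f_b$ and $f_{b'}$, the derivative $\partial(\Xi_{b0}-\Xi_{b'0})$ has size $\lambda^9|b-b'|\theta/\ell$, and the higher derivatives are no larger. Integration by parts shows that the cross terms are $O(\theta^\infty)$.

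Let $u^0$ be the part of $u$ which comes from $\psi^{(0)}$, and normalise so that $\|u^0\|=1$. For small $\delta$ we obtain
\begin{equation}\label{qm}
\|u-u^0\|\le C\epsilon,\qquad\|(P^2+W-E)u\|\le C\theta^{7/2}\lambda^4=o(h^{11/10}).
\end{equation}

\emph{Step 7: counting.} Functions $u^0$ with the same $c$ and different $j$ have disjoint supports. For $c\ne c'$ their inner products are $O(\theta^\infty)$. To see this, integrate by parts along rays from $c$, on which $\mathcal Y$ is constant. The other harmonic satisfies $-ih\partial_r\mathcal Y'=r^{-1}v'\cdot(c'-c)\mathcal Y'$. On the common support $|v'\cdot(c'-c)|\ge|c'-c|/2\ge\lambda^{10}\theta/2$, while $h\partial_r$ costs only $C\theta$ on the remaining factors.

Let $D_L\sim h^{2-d}$ be the dimension of the space of spherical harmonics of degree $L$. Put
\[
\mathsf S=\sum_{c,j}D_L\int|u^0\rangle\langle u^0|,
\]
where we integrate over the allowed planes with respect to the invariant probability measure. Schur's lemma and the almost orthogonality give $\mathsf S\le2$. There are about $(\lambda^{11}\theta)^{-2}$ centres and about $1/\theta$ values of $j$, and the allowed planes have measure about $\lambda^{4-2d}$. Hence $\Tr\mathsf S\ge h^{1-d}\lambda^{-C_d}$, with $C_d$ depending only on $d$.

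Consider the operator associated with the form $\|(P^2+W-E)u\|^2$ on $H_0^2(B(0,2))$, and let $\Pi$ be its spectral projection for $[0,h^{11/5}]$. By \eqref{qm}, $\|\Pi u^0\|\ge1/2$. So $\Tr\Pi\ge\frac12\Tr\Pi\mathsf S\ge\frac18\Tr\mathsf S$, which exceeds $h^{1-d+\delta'}$ if $\delta$ is small.
\end{proof}

\subsection{Proof of the lower bounds}

\begin{proof}[Proof of Theorems~\ref{main}(ii) and~\ref{main2}(ii)]
If $s<s_2$ or $s<(1+\gamma)/2$, then $\kappa<1+\gamma$. So it suffices to prove Theorem~\ref{main2}(ii), and to treat the case $s<3/4$, $d\ge3$ with $\kappa'=1+\gamma$.

Start with a smooth potential which equals $1$ outside a ball, $0$ on one cube and $-1$ on another. We show below that a smooth potential $V$ of this kind has arbitrarily small smooth perturbations in $\mathcal C^s$ for which $h^{d-\kappa'}|\mathcal R_\gamma|$ is arbitrarily large at some arbitrarily small $h$. The perturbation is supported in any prescribed ball inside the relevant cube, apart from an additive constant in Case~3. The construction can therefore be repeated.

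After decreasing $h$ slightly, we may assume that $0$ is not an eigenvalue. Then $\mathcal R_\gamma(h,\cdot)$ is continuous in $L^\infty$ at the perturbed potential. If the successive perturbations decrease fast enough, their sum converges in $\mathcal C^s$ and gives the required example. Note that Theorem~\ref{main}(i) applies to $V-E$ for smooth $V$, uniformly for small $E$.

\emph{Case 1: $\kappa=s(d+2\gamma)/(2+s)<\kappa'$.} Let $V=0$ on a ball $B$. Choose $U\in C_0^\infty((0,1)^d)$ with $\int U>0$ and $U_-\ne0$. Take it so small that $-\frac12\Delta+U\ge0$ on the unit cube with Neumann conditions. For small $\epsilon$ define $\ell$ by $h^2/\ell^2=\epsilon\ell^s$. Let $W=\epsilon\ell^s\sum_jU(x/\ell-j)$, summed over the cubes contained in $\frac12B$. Then $\|W\|_{\mathcal C^s}\le C\epsilon$, and $W$ increases the phase space term by at least $c_\epsilon h^{\kappa-d}$.

On the other hand $\frac12P^2+W\ge0$. Take $\chi_1^2+\chi_2^2=1$ with $\chi_1\in C_0^\infty(B)$ and $\chi_1=1$ on $\frac12B$. The IMS formula gives
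\[
H_h+W\ge\chi_1\big(\tfrac12P^2-Ch^2\big)\chi_1+\chi_2(H_h-Ch^2)\chi_2 .
\]
With Dirichlet conditions on $B$, the operator $\frac12P^2-Ch^2$ has $O(1)$ non-positive eigenvalues. So $\Tr g_\gamma(H_h+W)\le\Tr g_\gamma(H_h-Ch^2)+C$. Therefore $\mathcal R_\gamma(h,V+W)\le-c_\epsilon h^{\kappa-d}+Ch^{1+\gamma-d}$.

\emph{Case 2: $\kappa=2s<\kappa'$.} Here $s<1$ and $d/2+\gamma>2$. Let $\varphi$ be a bump function supported where $V=-1$. For large $M$ put
\[
W=a\varphi\cos(Mx_1/h),\qquad a=\epsilon(h/M)^s .
\]
Then $\|W\|_{\mathcal C^s}\le C\epsilon$. By Taylor's formula, the phase space term increases by at least $ca^2h^{-d}$ for small $h$, with $c$ independent of $M$.

Let $\Pi=\one_{(-\infty,0]}(H_h+W)$. Let $\vartheta=\vartheta(P)$ be a smooth cutoff which vanishes for $|p|\le M/8$ and equals $1$ for $|p|\ge M/4$. The compression of $H_h+W$ to $\{|p|\ge M/8\}$ is at least $M^2/100$, while $(H_h+W)\Pi\le0$. The Sylvester equation for $\vartheta\Pi$ therefore gives, for small $h$,
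\[
\|\vartheta\Pi\|\le100M^{-2}\|[V+W,\vartheta]\|\le CM^{-2}a .
\]
Since $(1-\vartheta)W(1-\vartheta)=O(h^\infty)$, it follows that $\|\Pi W\Pi\|\le CM^{-2}a^2$. By the min-max principle, $\Tr g_\gamma(H_h+W)\le\Tr g_\gamma(H_h-CM^{-2}a^2)$. For a fixed large $M$ we obtain $\mathcal R_\gamma(h,V+W)\le-\frac c2a^2h^{-d}+Ch^{1+\gamma-d}$.

\emph{Case 3: $s<3/4$, $d\ge3$ and $\kappa'=1+\gamma$.} Let $V=-A$ on a ball, with $A\in[\frac12,2]$. Put $\delta_1=\min(\delta_0,1/20)$. Take $W$ and $E$ from Proposition~\ref{cluster}, with parameter $h'$ and $\delta'=\delta_1/2$. Let $T=h'^{\delta_1}$ and $h=h'T\sqrt{A/E}$. Add to $V$ about $T^{-d}$ functions $\frac AEW((x-x_j)/T)$, placed in disjoint balls $B(x_j,2T)$, and call the result $V'$. Then $\|V'-V\|_{\mathcal C^s}\le CT^{1-s}\to0$. Since $h'^{11/10}=o(h)$, the operator $H'=P^2+V'$ has at least
\begin{equation}\label{many}
cT^{-d}h'^{1-d+\delta'}\ge c'T^{-1/2}h^{1-d}
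\end{equation}
eigenvalues in $[-h,h]$.

Let $\phi=\chi(\cdot/h)\geq0$, with $\chi$ as in Step~1 above. Then $\phi(t)=\int g_\gamma(t-\mu)f(\mu)\,d\mu$, where $f$ is a constant multiple of the Weyl derivative of $\phi$ of order $1+\gamma$. It vanishes for $\mu>2h$ and satisfies $|f(\mu)|\le Ch(h+|\mu|)^{-2-\gamma}$. The phase space term for $\phi$ is $O(h^{1-d})$, and $\mathcal R_\gamma(h,V'-\mu)=O(h^{-d})$ for $\mu\le2h$. So for every fixed small $\epsilon>0$,
\[
\Tr\phi(H')\le C_\epsilon h^{1-d}+Ch^{-\gamma}\sup_{|\mu|\le\epsilon}|\mathcal R_\gamma(h,V'-\mu)| .
\]
By \eqref{many}, for small $h'$ there is $|\mu|\le\epsilon$ with $|\mathcal R_\gamma(h,V'-\mu)|\ge cT^{-1/2}h^{1+\gamma-d}$. Since $T\to0$, the potential $V'-\mu$ is the required perturbation of $V$.
\end{proof}

\end{document}
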